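# Deterministic stable phase retrieval at the optimal redundancy, and explicit Euclidean sections of ℓ₁ with distortion O(log log N)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ we construct, in deterministic polynomial time, a frame of at most $(4+\varepsilon)d$ vectors in $\mathbb C^d$. Every signal can be recovered from noisy intensities in polynomial time, with noise amplification $(\log\log d)^{O_\varepsilon(1)}$. The constant 4 is optimal. With a random choice of frame, the amplification is independent of $d$.

The main ingredient is a deterministic construction of subspaces of $\ell_1^N$ of dimension $(1-\eta)N$ and Euclidean distortion $O_\eta(\log\log N)$. The best previous bound was $(\log N)^{O(\log\log\log N)}$.

## 1. Results

For $f_1,\dots,f_N\in\mathbb C^d$, write $\mathcal A(x)=(|\langle x,f_j\rangle|^2)_{j\le N}$. Call the frame *normalized* if $\|f_j\|\le\sqrt d$ for all $j$ and $\|\mathcal A(x)\|_1\le N\|x\|^2$ for all $x$. Put $\operatorname{dist}(x,x')=\min_{|\theta|=1}\|x-\theta x'\|$. If $\langle x,x'\rangle\ge0$, then $xx^*-x'x'^*$ has trace norm $\|x-x'\|\,\|x+x'\|$. Hence, for all $x,x'$,
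$$\|xx^*-x'x'^*\|_{\rm op}\ge\tfrac12\|x\|\operatorname{dist}(x,x').\tag{1}$$

### Phase retrieval

Bodmann and Hammen [BH2] sought frames with few vectors, an efficient decoder and explicit error bounds. The known results are as follows.

* Injectivity up to phase requires $N\ge4d-O(\log d)$ [HMW], and $4d-4$ vectors suffice [BH1, CEHV]. Decoders for explicit frames of $4d-4$ and $5d-6$ vectors appear in [Ph] and [Ke].
* The explicit frame of [BH2] has $6d-3$ vectors and a polynomial-time decoder. Its error bound has a constant of size $\exp(\Theta(d^3\log d))$ and requires noise below $\exp(-\Theta(d^2\log d))\|x\|^2$.
* For $Cd$ random vectors, with $C$ sufficiently large, semidefinite programming recovers every signal with a dimension-free error bound [CL].

**Theorem 1.** For every $\varepsilon>0$ there is $C$ such that the following holds for $d\ge C$. One can construct, in deterministic polynomial time, a normalized frame of $N\le(4+\varepsilon)d$ vectors in $\mathbb C^d$. Given $\mathbf a\in\mathbb Q^N$ and an integer $J\ge1$, a deterministic decoder outputs $\hat x$ such that, for every $x\in\mathbb C^d$,
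$$\|\hat x\hat x^*-xx^*\|_{\rm op}\le\kappa\,\frac{\|\mathbf a-\mathcal A(x)\|_1}{N}+2^{-J}\|x\|^2,\qquad\kappa=(\log\log d)^C.\tag{2}$$
The decoder runs in time polynomial in $J$ and the bit length of $\mathbf a$.

If the construction may use random bits, then with probability $1-o(1)$ the frame satisfies (2) with $\kappa=C$, simultaneously for all $x$ and $\mathbf a$.

By (1), this gives $\operatorname{dist}(\hat x,x)\le2\kappa\|\mathbf a-\mathcal A(x)\|_\infty/\|x\|+2^{1-J}\|x\|$. This is the form of the bound in [BH2], with no restriction on the noise. To my knowledge, even the randomized statement is new.

### Euclidean sections

The *distortion* of a subspace $X$ of $\mathbb R^N$ or $\mathbb C^N$ is $\sup_{0\ne x\in X}\sqrt N\|x\|_2/\|x\|_1$.

Every normalized frame satisfying (2) for all $J$ yields a subspace of distortion $O(\kappa)$. To see this, compare the signals $u+v$ and $u-v$ for orthonormal $u,v$. We get
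$$1\le\frac{2\kappa}N\sum_j|\langle u,f_j\rangle|\,|\langle v,f_j\rangle|.$$
Averaging over unit $v\perp u$ gives $N^{-1}\sum_j|\langle u,f_j\rangle|\ge1/(2\sqrt2\kappa)$.

Thus deterministic stable phase retrieval with $O(d)$ vectors contains the problem of derandomizing Kashin's theorem [Ka], which gives subspaces of proportional dimension and bounded distortion. Milman, Johnson–Schechtman and Szarek raised that problem; see [GLR], and [Bh] for its recent status.

The best deterministic bound in proportional dimension was $(\log N)^{O(\log\log\log N)}$, due to Guruswami, Lee and Razborov [GLR]. Bounded distortion is known in dimension $N/\exp((\log\log N)^{O(1)})$ [In], or with $N^\gamma$ random bits for any fixed $\gamma>0$ [GLW, IS].

Following [GLR], call $X$ *$(t,\theta)$-spread* if $\|x_{S^c}\|_2\ge\theta\|x\|_2$ for all $x\in X$ and all coordinate sets $S$ with $|S|\le t$.

**Theorem 2.** For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. For all large $N$, one can construct in deterministic polynomial time a rational $(\delta N,\delta/\log\log N)$-spread subspace $X\subset\mathbb R^N$ of dimension at least $(1-\eta)N$. In particular, $X$ has distortion $O_\eta(\log\log N)$.

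The last assertion holds because deleting the $\lfloor\delta N\rfloor$ largest entries of $x$ leaves Euclidean norm at most $\|x\|_1/\sqrt{\delta N}$.

Both theorems are asymptotic, and their constants are very large. Deterministic bounded distortion remains open. The proof of Theorem 1 shows that an explicit $(\delta N,\delta)$-spread subspace for each $\eta$ would make $\kappa$ constant.

### Methods and credit

The construction in [GLR] passes through $O(\log\log N)$ sparsity scales, and its losses multiply. We flatten each scale in a single step, so the losses add. From [GLR] we take the use of spectral and sum-product expansion together, and of Tanner constraints. The flattening step is inspired by the zig-zag product [RVW].

The frame uses the Alon–Edmonds–Luby shuffle [AEL] and a Wronskian argument, as in work on subspace designs [GK, GGH]. Its local measurements are related to those in [HMW, Ja, BH1]. The decoder uses a version of the kernel method of [BH2], followed by the prox-linear iteration of [DR].

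## 2. Results used

Throughout, "construct" means construct in deterministic polynomial time.

**(T1) Expanders.** For every $n$ and every power $\Delta$ of $1024$, one can construct $\Delta$ permutations $\pi_i$ of $[n]$ such that the operator $(\Pi g)(v)=\Delta^{-1}\sum_ig(\pi_iv)$ has norm at most $\Delta^{-2/5}$ on mean-zero functions. Indeed, take a bipartite Ramanujan multigraph of degree $1024$ from [Co], split it into perfect matchings, and use all words of a fixed length. The associated bipartite graph has the edges $(v,\pi_iv)$.

**(T2) Incidences** [SdZ, Theorem 3]. If $p$ is prime and $u\le cp^{15/11}$, then $u$ points and $u$ lines in $\mathbb F_p^2$ have $O(u^{22/15})$ incidences.

**(T3) Moments.** A multilinear polynomial $Q$ of degree at most 8 in independent random signs satisfies $\|Q\|_{L^q}\le(q-1)^4\|Q\|_{L^2}$ for $q\ge2$ [Bo]. For fixed $k$, one can construct a polynomial-size sample space of $k$-wise independent signs [ABI].

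**(T4) Kashin's theorem** ([Ka]; see [GLR, §2.3]). For each $\eta\in(0,1)$ there is $\delta_0>0$ such that the kernel of a random $\lfloor\eta n\rfloor\times n$ sign matrix is $(\delta_0n,\delta_0)$-spread with probability $1-o(1)$.

**(T5) Łojasiewicz's inequality** [BCR, Corollary 2.6.7]. Let $f,g$ be continuous semialgebraic functions on a compact semialgebraic set. If $f$ vanishes wherever $g$ does, then $|f|\le C|g|^\gamma$ for some $C$ and some $\gamma$ with $1/\gamma\in\mathbb N$.

## 3. Proof of Theorem 2

We first hash a sparse set into blocks that each contain few of its points. We then show that a vector with few nonzero entries in each block agrees with a flat vector modulo a fixed low-dimensional space.

### 3.1 Hashing with a bounded number of maps

A family $\mathcal H$ of maps on $[N]$ is *$(k,s)$-separating* if every set $S$ with $|S|\le k$ has a partition $(S_h)_{h\in\mathcal H}$ such that each fiber of $h$ contains at most $s$ points of $S_h$. We use three facts.

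* *Peeling.* It suffices that every nonempty $S$ with $|S|\le k$ meets some fiber of some $h$ in between $1$ and $s$ points. Assign those points to $h$, delete them, and repeat.
* *Merging.* Merging values in groups of size at most $g$ multiplies $s$ by at most $g$.
* *Composition.* Following a $(k,s)$-separating family by a $(k,s')$-separating family on its range gives a $(k,ss')$-separating family.

**Lemma 3.** For $1\le D\le N$, one can construct $O(1)$ maps $[N]\to[\lceil N/D\rceil]$ that are $(N/D,O(D^{1/100}))$-separating. The constants are absolute.

*Proof.* Let $H(\alpha,\sigma)$ be the following statement: for all $1\le K\le N$, one can construct $O(1)$ maps from $[N]$ to a set of size $O(NK^{-\alpha})$ that are $(N/K,O(K^{\alpha\sigma}))$-separating. For bounded $K$ the identity map suffices.

*Step 1: $H(1,3/5)$ holds.* Let $\Delta$ be the largest power of $1024$ not exceeding $K$, and let $n=\lceil N/\Delta\rceil$. Identify $[N]$ with a set of edges of the graph in (T1), and use the two endpoint maps. Put $s=2\Delta^{3/5}$.

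Suppose that $0<|S|\le N/K\le n$ and that every vertex touched by $S$ meets more than $s$ edges of $S$. Then $S$ touches fewer than $|S|/s$ vertices on each side. The expander mixing lemma gives
$$|S|\le\frac{\Delta|S|^2}{s^2n}+\frac{\Delta^{3/5}|S|}{s}\le\tfrac34|S|.$$
This is impossible, so peeling applies.

*Step 2: if $\sigma\le3/5$, then $H(\alpha,\sigma)$ implies $H(\alpha/3,21\sigma/22)$.* Put $Q=\lceil K^\alpha\rceil$. Cut the fibers of each given map into a total of $O(N/Q)$ cells of size at most $Q$. Choose a prime $p\in[Q^{1/3},2Q^{1/3}]$. Identify each cell with a subset of the $p^3$ incident pairs (point, nonvertical line) in $\mathbb F_p^2$. Replace the map by the two maps recording (cell, point) and (cell, line). Their ranges have size $O(NQ^{-1/3})$.

It remains to separate sets of size $O(Q^\sigma)$ inside one cell. Put $s=CQ^{7\sigma/22}$. Suppose such a set $I\neq\emptyset$ uses each of its points and lines more than $s$ times. Then it uses at most $|I|/s=O(p^{27/22})$ points, and at most that many lines. Since $27/22<15/11$, (T2) gives $|I|=O((|I|/s)^{22/15})$. That is, $s=O(|I|^{7/22})$, which is false for large $C$. So peeling applies, with $s=O(K^{(\alpha/3)(21\sigma/22)})$.

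*Step 3.* A bounded number of repetitions gives $H(\alpha,\sigma)$ with $\sigma\le1/200$ and $1/\alpha\in\mathbb N$. Put $K=D^{1/200}$ and $N_j=\lceil NK^{-j\alpha}\rceil$ for $0\le j\le199/\alpha$. Then $N_j/K\ge N/D\ge1$.

After merging, we have $(N/D,O(K^{\alpha\sigma}))$-separating families of maps $[N_j]\to[N_{j+1}]$. Their composition is $(N/D,O(K))$-separating and has range $[\lceil NK/D\rceil]$. Finally, merge values in groups of size $\lceil K\rceil$. The resulting multiplicity is $O(K^2)=O(D^{1/100})$. ∎

### 3.2 A dictionary whose sparse combinations are flat

Let $G$ be an $\mathbb F_2$-vector space of size $D$, with characters $\chi_a$ for $a\in G$. Write $\hat g(b)=D^{-1}\sum_tg(t)\chi_b(t)$. All norms use counting measure.

**Lemma 4.** For large $D$, one can construct $\theta_1,\dots,\theta_D:G\to\{\pm1\}$ with the following property. If $g=\sum_{i<j}\sum_ac_{ija}\theta_i\theta_j\chi_a$ has real coefficients, at most $D^{1/5}$ of them nonzero, then
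$$\|\hat g\|_2^2\le2\|c\|_2^2,\qquad\|\hat g\|_4^4\le13\|c\|_2^4/D.$$

*Proof.* Let $\psi$ range over the dictionary $(\theta_i\theta_j\chi_a)_{i<j,\,a}$, which has at most $D^3$ members. We require
$$\Big|\sum_t\psi(t)\psi'(t)\Big|\le D^{4/5},\qquad\Big|{\sum}^*\psi_1(t_1)\psi_2(t_2)\psi_3(t_3)\psi_4(t_4)\Big|\le D^{8/5}.\tag{3}$$
The first condition is imposed on pairs with distinct indices, and the second on all quadruples. The starred sum runs over distinct $t_1,\dots,t_4$ with sum zero.

Choose the values $\theta_i(t)$ to be independent random signs. The first sum is either zero or a signed sum of $D$ distinct monomials, so its second moment is at most $D$. Each term of the second sum is a signed multilinear monomial of degree 8. This monomial determines the set $\{t_1,\dots,t_4\}$, so the second moment is at most $24D^3$.

By (T3) with $q=130$, each of the $O(D^{12})$ conditions fails with probability $O(D^{-13})$. This calculation uses only $1040$-wise independence. We can therefore find signs satisfying (3) by searching a polynomial-size sample space.

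Now $\|c\|_1^2\le D^{1/5}\|c\|_2^2$, so
$$\|\hat g\|_2^2=D^{-1}\sum_tg(t)^2\le\|c\|_2^2+D^{-1/5}\|c\|_1^2\le2\|c\|_2^2.$$
Also,
$$\|\hat g\|_4^4=D^{-3}\sum_{t_1+t_2+t_3+t_4=0}g(t_1)g(t_2)g(t_3)g(t_4).$$
If two of the $t_i$ coincide, so do the other two. Such terms sum to $3(\sum g^2)^2-2\sum g^4$. Hence
$$\|\hat g\|_4^4\le3D^{-1}\|\hat g\|_2^4+D^{-7/5}\|c\|_1^4\le13\|c\|_2^4/D.\qquad∎$$

### 3.3 Flattening one scale

**Lemma 5.** Let $D$ be a sufficiently large power of two. Let $R\le D^{1/100}$ be a positive integer with $DR\le N$. Let $h$ be a map from Lemma 3, and let $s=O(D^{1/100})$ be the multiplicity given there. One can construct a subspace $X_{D,h}\subset\mathbb R^N$ of codimension at most $4N/R$ with the following property.

Suppose that $\|z\|_2\le1$, that $\|z\|_\infty^2\le D^{1.01}/N$, and that $z$ has at most $s$ nonzero entries in each fiber of $h$. Then there is $f\in\mathbb R^N$ with
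$$z-f\perp X_{D,h},\qquad\|f\|_2\le2\sqrt R\,\|z\|_2,\qquad\|f\|_4\le3\sqrt R\,N^{-1/4}.$$

*Proof.* Cut the fibers of $h$ into at most $3N/D$ cells of size at most $D$. Put $n=\lceil3N/(DR)\rceil\le4N/(DR)$. After padding with zeros, write $x\in\mathbb R^N$ as $(x_{v,r})_{v\in[n],r\in[R]}$, where each block $x_{v,r}\in\mathbb R^G$ holds at most one cell.

Let $\Delta$ be the largest power of $1024$ not exceeding $D^{1/20}$, and take permutations $\pi_i$ of $[n]$ from (T1). Index $\Delta R$ of the functions in Lemma 4 as $\theta_{i,r}$. Define the orthogonal matrices
$$U_{i,r}=\big(D^{-1/2}\theta_{i,r}(t)\chi_a(t)\big)_{t,a\in G},$$
and put
$$(\Phi x)_u=\Delta^{-1/2}\sum_{i,r}U_{i,r}\,x_{\pi_i^{-1}u,\,r}\qquad(u\in[n]).$$
Let $X_{D,h}=\{x\in\mathbb R^N:\Phi x=0\}$. Its codimension is at most $nD\le4N/R$. It is rational, since $\sqrt{\Delta D}\,\Phi$ is an integer matrix.

Set $F=z-\Phi^{\mathsf T}\Phi z$, and let $f$ be the restriction of $F$ to the original coordinates. Then $z-f\perp X_{D,h}$. The diagonal terms of $\Phi^{\mathsf T}\Phi z$ cancel $z$, leaving
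$$F_{v,r}=-\frac1\Delta\sum_i\ \sum_{(j,r')\ne(i,r)}U_{i,r}^{\mathsf T}U_{j,r'}\,z_{\pi_j^{-1}\pi_iv,\,r'}.$$
Column $a$ of $U_{i,r}^{\mathsf T}U_{j,r'}$ is the Fourier transform of $\theta_{i,r}\theta_{j,r'}\chi_a$. So $F_{v,r}$ is the Fourier transform of a dictionary combination with at most $\Delta^2Rs=O(D^{0.12})\le D^{1/5}$ terms.

Put $w(v)=\sum_r\|z_{v,r}\|_2^2$ and $q=\Pi\Pi^{\mathsf T}w$. Each dictionary element occurs at most twice in $F_{v,r}$, so the coefficient vector has squared norm at most $2q(v)$. Lemma 4 gives
$$\|F\|_2^2\le4R\|q\|_1=4R\|z\|_2^2,\qquad\|F\|_4^4\le52R\|q\|_2^2/D.$$

We have $\|w\|_1\le1$ and $n\|w\|_\infty\le nRs\|z\|_\infty^2=O(D^{0.02})$. On the other hand, $\Delta^{-8/5}=O(D^{-0.08})$. Therefore
$$\|q\|_2^2\le\|w\|_1^2/n+\Delta^{-8/5}\|w\|_2^2\le2/n.$$
Thus $\|F\|_4^4\le104R/(nD)\le35R^2/N$. ∎

### 3.4 Combining the scales

It suffices to treat $N$ a power of two and obtain codimension at most $\eta N/2$. For other lengths, pass to the next power of two and set the extra coordinates to zero. Constants may now depend on $\eta$. Put $\tau=\log\log N$.

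Let $D_0=2N$, and let $D_i$ be the least power of two with $D_i^{1.01}\ge D_{i-1}$. Stop at the last index $T$ with $D_T\ge\tau^{200}$. Then $T=O(\tau)$ and $D_T\le\tau^{202}$.

Take $R=\lceil C\tau\rceil$, and let $X'$ be the intersection of the spaces $X_{D_i,h}$ over $1\le i\le T$ and all maps $h$ at scale $D_i$. The conditions on $D$ and $R$ in Lemma 5 hold for large $N$. For large $C$, the codimension of $X'$ is at most $\eta N/4$.

Let $x\in X'$ be a unit vector, and rank its entries by decreasing magnitude. Let $z_i$ consist of the entries with rank in $(N/D_{i-1},N/D_i]$, and let $x_{\rm tail}=x-\sum_iz_i$. Then
$$|\operatorname{supp}z_i|\le N/D_i,\qquad\|z_i\|_\infty^2\le D_i^{1.01}/N,\qquad\|x_{\rm tail}\|_4^4\le D_T/N.$$

Split each $z_i$ by Lemma 3. This gives $O(T)$ pieces with disjoint supports. Replace each piece by the vector supplied by Lemma 5, and let $f$ be the sum of these vectors and $x_{\rm tail}$. Then $\langle x,f\rangle=1$, and
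$$\|f\|_2\le1+O(\sqrt{RT})=O(\tau),$$
$$\|f\|_4\le\big(D_T^{1/4}+O(T\sqrt R)\big)N^{-1/4}\le\tfrac12\tau^{51}N^{-1/4}.$$
If $|S|\le N\tau^{-204}$, then $\|f_S\|_2\le|S|^{1/4}\|f\|_4\le\frac12$. Hence $\frac12\le\|x_{S^c}\|_2\|f\|_2$. We have proved that
$$X'\text{ is }(N\tau^{-204},\,c/\tau)\text{-spread}.\tag{4}$$

### 3.5 Reaching sets of linear size

Take a rational $\delta_0$ from (T4) with parameter $\eta/8$. Let $\Delta$ be the least power of $1024$ with $4\delta_0^{-2}\Delta^{-4/5}\le\tau^{-204}$. Search through sign matrices for a $(\delta_0\Delta,\delta_0)$-spread space $X_0\subset\mathbb R^\Delta$ of codimension at most $\eta\Delta/8$. Since $\Delta=\tau^{O(1)}$, this takes time $\exp(\Delta^{O(1)})=N^{o(1)}$.

Identify $[N]$ with the edges of the graph in (T1) that has $n=N/\Delta$ vertices on each side. Let $X$ consist of those $x\in X'$ whose restriction to the edges at each vertex lies in $X_0$. Its codimension is at most $\eta N/2$.

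Let $|S|\le\delta_0^2N/2$. Let $V_1$ be the set of left vertices meeting more than $\delta_0\Delta$ edges of $S$, and let $S_1$ be the set of all edges at $V_1$. Then $|V_1|\le\delta_0n/2$. Let $V_2$ be the set of right vertices meeting more than $\delta_0\Delta$ edges of $S_1$, and let $S_2$ be the set of all edges at $V_2$.

By (T1), $|V_2|(\delta_0/2)^2\le\Delta^{-4/5}n$. Thus $|S_2|\le N\tau^{-204}$. Apply the spread property of $X_0$ at the left vertices outside $V_1$, then at the right vertices outside $V_2$, and then use (4). For $x\in X$ this gives
$$\|x_{S^c}\|_2\ge\delta_0\|x_{S_1^c}\|_2\ge\delta_0^2\|x_{S_2^c}\|_2\ge(c\delta_0^2/\tau)\|x\|_2.$$
This proves Theorem 2. ∎

## 4. The frame

The notation of Section 3 is no longer in force. All constants now depend only on $\varepsilon$.

### 4.1 Construction

Choose $\eta>0$ and an even integer $\ell\ge6$ with
$$\frac{4\ell}{(\ell-4)(1-\eta)}<4+\varepsilon.$$
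Take $\delta$ from Theorem 2. Choose a power $k$ of $1024$ with $\ell k^{-2/5}\le\sqrt{\delta/20}$, and set
$$b=k(\ell/2-2),\qquad n=k\ell,\qquad m=\lceil d/((1-\eta)b)\rceil.$$

**Outer code.** Apply Theorem 2 in $\mathbb R^{bm}$. Choose $d$ orthogonal rational vectors in the resulting subspace, with norms in $[\sqrt m/2,\sqrt m]$. They define a complex-linear map $x\mapsto(y_u(x))_{u\in[m]}\in(\mathbb C^b)^m$ with
$$\tfrac14\|x\|^2\le\frac1m\sum_u\|y_u(x)\|^2\le\|x\|^2.$$
Complexification preserves the spread property. So for some integer $2\le L=O(\log\log d)$ and every $x$,
$$\|y_u(x)\|\ge\|x\|/L\quad\text{for at least }\delta m\text{ indices }u.\tag{5}$$
Using (T4) in place of Theorem 2 gives $L=O(1)$ with probability $1-o(1)$. We will prove (2) with $\kappa=L^{O(1)}$, which gives both parts of Theorem 1.

**Shuffle.** Regard $w\in\mathbb C^b$ as a polynomial of degree less than $b$. Let $w^{r,i}$ be its $i$th Taylor coefficient at the point $r\in\{0,\dots,k-1\}$. Take permutations $\pi_0,\dots,\pi_{k-1}$ of $[m]$ from (T1). We write $u$ for left vertices and $e$ for right vertices. Define $z_e(x)\in\mathbb C^n$ by interleaving:
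$$z_e(x)_{r+ki}=y_u(x)^{r,i},\qquad\text{where }\pi_ru=e,\quad0\le r<k,\quad0\le i<\ell.$$
Then $\|z_e(x)\|\le C\max_{u\sim e}\|y_u(x)\|$, and so $m^{-1}\sum_e\|z_e(x)\|^2\le C\|x\|^2$.

**Measurements.** For $z\in\mathbb C^n$, write $z[s]=\sum_{a<n}z_as^a$. Let $\omega=(3+4\mathrm i)/5$, which has modulus one and is not a root of unity. For a rational $\beta\in(0,1)$, fixed in §5.2, we measure
$$|z_e(x)[\beta j]|^2\quad\text{and}\quad|z_e(x)[\omega\beta j]|^2\qquad(e\in[m],\ 1\le j\le n).$$
There are $N=2nm\le(4+\varepsilon)d$ measurements for large $d$. Multiplying the frame by a constant normalizes it.

For real $s$, both $|z[s]|^2$ and $|z[\omega s]|^2$ are polynomials in $s$. Let $B(z)\in\mathbb R^{2n}$ list their coefficients of degree less than $n$, and put $\mathcal B(x)=(B(z_e(x)))_e$. For an array $g=(g_e)_{e\in[m]}$, let $|g_e|$ be the $\ell_1$ norm of $g_e$, and let $\|g\|_\diamond=m^{-1}\sum_e|g_e|$.

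Interpolate each list of $n$ measured intensities, at the nodes $\beta j$, by a polynomial of degree less than $n$. Let $\mathcal Q(x)$ be the array of coefficients. For $n\le a\le2n-2$, the interpolant of $s^a$ has coefficients $O(\beta)$. Thus
$$\|\mathcal Q(x)-\mathcal B(x)\|_\diamond\le C\beta\|x\|^2.\tag{6}$$
Both $\mathcal Q(x)$ and $\mathcal B(x)$ are linear functions of $xx^*$. Interpolating the data $\mathbf a$ in the same way gives an array $g$ with
$$\|g-\mathcal Q(x)\|_\diamond\le C\beta^{-n}\|\mathbf a-\mathcal A(x)\|_1/N.\tag{7}$$

### 4.2 What one right vertex reveals

Write
$$z^\flat=(z_a)_{a<n/2},\qquad P(z,\tilde z)=(z_a\tilde z_{a'}-z_{a'}\tilde z_a)_{a+a'<n}.$$

**Lemma 6.** $B(z)=0$ if and only if $z^\flat=0$. On any fixed ball there are constants $C$ and $\gamma\in(0,1]$ such that, with $\Theta=|B(z)-B(\hat z)|$:

(a) $\|P(\hat z,z)\|+\big|\|z^\flat\|-\|\hat z^\flat\|\big|\le C\Theta^\gamma$;

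(b) $\|\hat z^\flat\|\,\|P(z,\tilde z)\|\le C(\Theta+\|P(\hat z,\tilde z)\|)^\gamma$;

(c) $\|P(z,\tilde z)\|\le C(\|z^\flat\|+\|\tilde z^\flat\|)$.

*Proof.* If $a+a'<n$, then one of the two indices is less than $n/2$. This proves (c), and shows that $z^\flat=0$ implies $B(z)=0$.

Suppose the first nonzero coordinate of $z$ has index $o<n/2$. The first nonzero coefficient in $B(z)$ is then $|z_o|^2$, in degree $2o$. For $h\ge1$, the two coefficients of degree $2o+h$ are
$$2\operatorname{Re}(z_{o+h}\bar z_o)\quad\text{and}\quad2\operatorname{Re}(\omega^hz_{o+h}\bar z_o),$$
plus terms involving only earlier coordinates. Since $\omega^h\notin\mathbb R$, induction shows that $B(z)$ determines $o$, and determines $(z_a)_{a<n-o}$ up to a common phase.

For such a $z$ we also have
$$P(z,\tilde z)=0\iff(\tilde z_a)_{a<n-o}\in\mathbb C\cdot(z_a)_{a<n-o}.$$
The forward implication uses the minors with $a'=o$. For the converse, note that if $a+a'<n$, then either one index is less than $o$ or both are less than $n-o$.

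It follows that the left sides of (a) and (b) vanish whenever their right sides do. Now apply (T5). ∎

### 4.3 Two global estimates

By Hermite interpolation, any $b$ initial Taylor coefficients at the points $0,\dots,k-1$ determine $w\in\mathbb C^b$. There are finitely many such patterns of coefficients, so there is $c_0>0$ with the following property. For a unit vector $w$, let $o_r(w)$ be the least $i<\ell$ with $|w^{r,i}|\ge c_0$, or $\ell$ if there is none. Then
$$\frac1k\sum_ro_r(w)\le\frac bk=\frac\ell2-2.\tag{8}$$

**Lemma 7.** There are constants $\xi,c>0$ such that the following holds with $\zeta=cL^{-6}$. For every orthonormal pair $x,\tilde x$, more than $\xi m$ right vertices satisfy $\|P(z_e(x),z_e(\tilde x))\|>\zeta$.

*Proof.* Put $\xi=\delta/(2k+4)$ and suppose the assertion fails. Write $y_u=y_u(x)$ and $\tilde y_u=y_u(\tilde x)$. Call $u$ *clean* if $\|y_u\|^2+\|\tilde y_u\|^2\le1/\xi$ and every neighbor $e$ of $u$ has $\|P(z_e(x),z_e(\tilde x))\|\le\zeta$. At most $(k+2)\xi m=\delta m/2$ left vertices are not clean.

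*Step 1: at a clean vertex, the two blocks are almost parallel.* Let $u$ be clean, and consider the Wronskian $W=y_u\tilde y_u'-y_u'\tilde y_u$. Its $j$th Taylor coefficient at $r$ is
$$\sum_{i+i'=j+1}i'\big(y_u^{r,i}\tilde y_u^{r,i'}-y_u^{r,i'}\tilde y_u^{r,i}\big).$$
Note that
$$i+i'\le\ell-2\quad\Longrightarrow\quad(r+ki)+(r'+ki')<n\quad\text{for all }r,r'<k.\tag{9}$$
So these Taylor coefficients are $O(\zeta)$ for $j\le\ell-3$. There are $k(\ell-2)>2b>\deg W$ of them, and hence $\|W\|=O(\zeta)$.

Linearly independent polynomials have a nonzero Wronskian. By compactness of the set of orthonormal pairs, $\|W\|\ge c\|y_u\wedge\tilde y_u\|$. Thus the matrix with columns $y_u,\tilde y_u$ has second singular value $O(\sqrt\zeta)$. There are therefore a unit vector $w_u$ and bounded scalars $\alpha_u,\tilde\alpha_u$ with
$$y_u=\alpha_uw_u+O(\sqrt\zeta),\qquad\tilde y_u=\tilde\alpha_uw_u+O(\sqrt\zeta).$$

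*Step 2: any two large sets are linked.* Let $U,U'$ be sets of at least $\delta m/20$ clean vertices each. We claim that some $u\in U$ and $u'\in U'$ satisfy
$$|\alpha_u\tilde\alpha_{u'}-\alpha_{u'}\tilde\alpha_u|=O(\sqrt\zeta).\tag{10}$$

Define $g_U(e)=\min\{o_r(w_u):u\in U,\ \pi_ru=e\}$, with value $\ell$ if the set is empty. By (8), $\Pi g_U\le\ell/2-2$ on $U$. If the mean $\bar g$ of $g_U$ exceeded $\ell/2-1$, we would have
$$\sqrt{\delta m/20}<\|\Pi g_U-\bar g\|_2\le k^{-2/5}\ell\sqrt m,$$
contrary to the choice of $k$. The same bound holds for $U'$, so some $e$ has $g_U(e)+g_{U'}(e)\le\ell-2$.

Choose $(u,r)$ and $(u',r')$ attaining these two minima, with values $i$ and $i'$. By (9), one entry of $P(z_e(x),z_e(\tilde x))$ equals
$$w_u^{r,i}\,w_{u'}^{r',i'}\,(\alpha_u\tilde\alpha_{u'}-\alpha_{u'}\tilde\alpha_u)+O(\sqrt\zeta).$$
This entry has modulus at most $\zeta$, and the first two factors have modulus at least $c_0$. This proves (10).

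*Step 3: contradiction.* Let $V_1$ be the set of clean vertices with $\|y_u\|\ge1/L$. By (5), $|V_1|\ge\delta m/2$. On $V_1$ we have $|\alpha_u|\ge1/(2L)$, so $\phi_u=\tilde\alpha_u/\alpha_u$ is $O(L)$. For pairs in $V_1$, (10) implies $|\phi_u-\phi_{u'}|\le t$, where $t=CL^2\sqrt\zeta$.

Let the real and imaginary parts of $\phi$ be medians of those of $\phi_u$ over $V_1$. Each of the four sets
$$\{u\in V_1:\pm\operatorname{Re}(\phi_u-\phi)>t\},\qquad\{u\in V_1:\pm\operatorname{Im}(\phi_u-\phi)>t\}$$
has fewer than $\delta m/20$ elements. Otherwise Step 2 would link it to the half of $V_1$ on the other side of the median. Hence $V_2=\{u\in V_1:|\phi_u-\phi|\le2t\}$ has at least $3\delta m/10$ elements.

Since $\|\tilde x-\phi x\|\ge1$, (5) gives a set $V_3$ of at least $\delta m/2$ clean vertices with $\|\tilde y_u-\phi y_u\|\ge1/L$. By Step 2, some $u\in V_2$ and $u'\in V_3$ have $|\tilde\alpha_{u'}-\phi_u\alpha_{u'}|=O(L\sqrt\zeta)$. Consequently
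$$1/L\le\|\tilde y_{u'}-\phi y_{u'}\|=O(L^2\sqrt\zeta).$$
This is false for $\zeta=cL^{-6}$ with $c$ small. ∎

The vector $z_e(x)$ can be large while $B(z_e(x))$ is small. The next lemma lets the decoder detect this from nearby data. For a nonnegative function $h$ on the right vertices, put
$$(Hh)_e=\sum_{e'}(2k)^{-\operatorname{d}(e,e')}h_{e'},$$
where $\operatorname{d}$ is graph distance. Then $h\le Hh$ and $\sum Hh\le2\sum h$. For an array $g$, write $|g|$ for the function $e\mapsto|g_e|$.

**Lemma 8.** For all $x$ and $e$, we have $\|z_e(x)\|^2\le C(H|\mathcal B(x)|)_e$. Moreover, $\|\mathcal B(x)\|_\diamond\asymp\|x\|^2$.

*Proof.* Assume $x\ne0$. Choose a left vertex $u$ maximizing $(2k)^{-\operatorname{d}(e,u)}\|y_u\|^2$, and rescale so that $\|y_u\|=1$. Blocks at distance two from $u$ then have norm at most $2k$.

By (8), some neighbor $e'$ of $u$ has $\|z_{e'}^\flat\|\ge c_0$. It also has $\|z_{e'}\|\le C$. Lemma 6 and compactness give $|B(z_{e'})|\ge c$. So for every neighbor $u_0$ of $e$,
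$$(H|\mathcal B(x)|)_e\ge c(2k)^{-\operatorname{d}(e,u)-1}\|y_u\|^2\ge c(2k)^{-2}\|y_{u_0}\|^2.$$
This proves the first assertion. Summing over $e$ with $u_0=\pi_0^{-1}e$ gives $\|\mathcal B(x)\|_\diamond\ge c\|x\|^2$. The reverse bound follows from $|B(z)|\le C\|z\|^2$. ∎

## 5. The decoder

### 5.1 A first approximation by the kernel method

**Proposition 9.** For $0<\rho\le1/3$ there is $\sigma(\rho)\ge(\rho/L)^C$ with the following property. If $x\ne0$ and $\|g-\mathcal B(x)\|_\diamond\le\sigma(\rho)\|x\|^2$, then from $g$ one can compute $x_0$ with $\operatorname{dist}(x_0,x)\le\rho\|x\|$. The time is polynomial in the input length and $1/\sigma(\rho)$.

*Proof.* Let $\gamma$ be the exponent in Lemma 6 for a sufficiently large fixed ball. For a small constant $c_1$, chosen last, put
$$t=c_1\rho\zeta,\qquad\Lambda=(t\zeta)^{-1/\gamma},\qquad\sigma=(t/\Lambda)^{4/\gamma}.$$
Rescale so that $1\le\|g\|_\diamond<4$. By Lemma 8, $\|x\|\asymp1$. Write $z_e=z_e(x)$ and $\nu_e=|g_e-B(z_e)|$. The mean of $\nu$ is $O(\sigma)$.

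*Local estimates.* The algorithm *keeps* $e$ if $(H|g|)_e\le32/\xi$. At most $\xi m/4$ vertices are discarded. By Lemma 8, a kept vertex satisfies $\|z_e\|^2\le C(1+(H\nu)_e)$.

For the analysis, call a kept vertex *good* if $(H\nu)_e\le\sqrt\sigma$, and *bad* otherwise. Good vertices have $\|z_e\|\le C_0$ for a constant $C_0$. There are $O(\sqrt\sigma\,m)$ bad vertices, and
$$\sum_{e\text{ bad}}\|z_e\|^2=O(\sqrt\sigma\,m).\tag{11}$$

For each kept $e$, choose $\hat z_e$ minimizing $|B(\hat z_e)-g_e|$ over a rational $\sqrt\sigma$-net of the ball of radius $C_0$. The net has $\sigma^{-O(1)}$ points, because $n$ is constant. For good $e$ we obtain $|B(\hat z_e)-B(z_e)|=O(\sqrt\sigma)$.

*The linear system.* Put $K_e=0$ for discarded vertices. For kept vertices, put
$$K_e\tilde x=\begin{cases}z_e(\tilde x)^\flat&\text{if }\|\hat z_e^\flat\|\le t,\\ \Lambda\,P(\hat z_e,z_e(\tilde x))&\text{otherwise.}\end{cases}$$
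Let $K=m^{-1/2}(K_e)_e$.

By Lemma 6(a), $\|K_ex\|\le t+O(\Lambda\sigma^{\gamma/2})$ for good $e$. By (11), the bad vertices contribute $O(\Lambda\sigma^{1/4})$ to $\|Kx\|$. Hence
$$\|Kx\|=O(t).\tag{12}$$

Now let $\tilde x\perp x$ be a unit vector. Start with the vertices supplied by Lemma 7. Remove the discarded ones, the bad ones, and those where $\|z_e(\tilde x)\|$ exceeds a large constant. Each of these three classes has at most $\xi m/4$ members. At least $\xi m/4$ good vertices remain, each with $\|P(z_e,z_e(\tilde x))\|\ge c\zeta$. Fix one of them.

* If $\|\hat z_e^\flat\|\le t$, then Lemma 6(a) and (c) give $c\zeta\le Ct+C\|K_e\tilde x\|$.
* Otherwise Lemma 6(b) gives $ct\zeta\le C(\sqrt\sigma+\|K_e\tilde x\|/\Lambda)^\gamma$. By the choice of $\Lambda$ and $\sigma$, this implies $\|K_e\tilde x\|\ge c-t$.

For small $c_1$, both cases give $\|K_e\tilde x\|\ge c\zeta$. Therefore
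$$\|K\tilde x\|\ge c\zeta\|\tilde x\|\qquad\text{for all }\tilde x\perp x.\tag{13}$$

*Output.* Compute a unit vector $v$ such that $\|Kv\|$ is within $t$ of the least singular value of $K$. By (12) and (13), the component of $v$ orthogonal to $x$ has norm $O(t/\zeta)=O(c_1\rho)$. It follows that
$$\|\mathcal B(v)\|_\diamond=\|\mathcal B(x)\|_\diamond/\|x\|^2+O(c_1\rho).$$
So $x_0=(\|g\|_\diamond/\|\mathcal B(v)\|_\diamond)^{1/2}v$ satisfies $\operatorname{dist}(x_0,x)=O(c_1\rho)$. Take $c_1$ small and output a sufficiently close rational approximation. ∎

### 5.2 Refinement and proof of Theorem 1

**A lower Lipschitz bound.** Let $\sigma_0=\sigma(1/3)$. Suppose $u\perp v$, $u\ne0$ and $\|u\|\ge\|v\|$. Then
$$\|\mathcal B(u)-\mathcal B(v)\|_\diamond>\sigma_0\|u\|^2.$$
Otherwise $v\ne0$ by Lemma 8. On input $\mathcal B(v)$, Proposition 9 would then return a point within distance $\|u\|/3$ of both $u$ and $v$. This is impossible, since $\operatorname{dist}(u,v)\ge\|u\|$.

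By the spectral theorem, every difference $xx^*-x'x'^*$ equals $\pm(uu^*-vv^*)$ for orthogonal $u,v$ with $\|u\|\ge\|v\|$. If $\beta\le c\sigma_0$, then (6) and (1) give
$$\|\mathcal Q(x)-\mathcal Q(x')\|_\diamond\ge\mu\|x\|\operatorname{dist}(x,x'),\qquad\mu=\sigma_0/4.\tag{14}$$

**Parameters.** Fix $C_2\ge1$ such that $\|\mathcal Q(h)\|_\diamond\le C_2\|h\|^2$ for all $h$ and all $\beta\le1$. With $c$ small, set
$$\rho=\frac{\mu}{8C_2},\qquad\beta=c\min\{\sigma_0,\sigma(\rho)\},\qquad\nu_0=\min\Big\{\frac{\sigma(\rho)}2,\frac{\mu\rho}4\Big\}.$$
All three are at least $L^{-O(1)}$. This completes the definition of the frame.

**The algorithm.** Interpolate $\mathbf a$ to obtain $g$. If $g=0$, output zero. Otherwise compute $x_0$ by the procedure of Proposition 9. Let $x_{j+1}$ minimize
$$F_j(x')=\|\mathcal Q(x')-\mathcal Q(x'-x_j)-g\|_\diamond+C_2\|x'-x_j\|^2.$$
The expression inside the first norm is real-affine in $x'$, so this is a convex quadratic program. If any iterate has $\|x_j\|^2>C_3\|g\|_\diamond$, where $C_3$ is a large constant, stop and output zero. Otherwise output $\hat x=x_{J+2}$.

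Fix $x$ and put $\nu=\|g-\mathcal Q(x)\|_\diamond$.

**Small noise: $\nu\le\nu_0\|x\|^2$.** If $x=0$, then $g=0$ and the output is exact, so assume $x\ne0$. Put $r_j=\operatorname{dist}(x_j,x)$. By (6), Proposition 9 applies and gives $r_0\le\rho\|x\|$.

For every $x'$ we have $\|\mathcal Q(x')-g\|_\diamond\le F_j(x')$. At the unimodular multiple of $x$ nearest to $x_j$, the value of $F_j$ is at most $\nu+2C_2r_j^2$. So (14) gives
$$\mu\|x\|\,r_{j+1}\le2\nu+2C_2r_j^2.$$
Whenever $r_j\le\rho\|x\|$, it follows that
$$r_{j+1}\le\frac{2\nu}{\mu\|x\|}+\frac{r_j}4\le\tfrac34\rho\|x\|.$$
By induction, $r_j\le\rho\|x\|$ and $r_j\le4^{-j}\|x\|+3\nu/(\mu\|x\|)$ for all $j$. Since $\|g\|_\diamond\asymp\|x\|^2$, the stopping rule is never triggered. Hence
$$\|\hat x\hat x^*-xx^*\|_{\rm op}\le3\|x\|\,r_{J+2}\le9\nu/\mu+2^{-J-1}\|x\|^2.$$

To keep bit lengths polynomial, round each iterate to accuracy $c\rho2^{-J}\|g\|_\diamond^{1/2}$. This preserves $r_j\le\rho\|x\|$ and adds at most $2^{-J-1}\|x\|^2$ to the final error.

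**Large noise: $\nu>\nu_0\|x\|^2$.** The stopping rule ensures $\|\hat x\|^2\le C_3\|g\|_\diamond=O(\|x\|^2+\nu)$. Thus
$$\|\hat x\hat x^*-xx^*\|_{\rm op}\le\|\hat x\|^2+\|x\|^2=O(\nu/\nu_0).$$

In both cases, (7) yields (2) with $\kappa=O(\beta^{-n}/\nu_0)=L^{O(1)}$. This proves Theorem 1. ∎
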